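\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Db}{\mathbf D^b}
\newcommand{\Kb}{\mathbf K^b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
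\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Splitting conflations and the separativity problem]{On splitting the conflations of a one-sided exact category, and the separativity problem for exchange rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A one-sided exact category can be closed under Quillen's obscure axiom without changing its $K$-theory. We show that a deflation-exact category with kernels, linear over a field, can be enlarged much further. It admits a faithful exact functor to an abelian category in which every short exact sequence splits; this functor is injective on all $K$-groups and is an order embedding on $K_0$.

Such abelian categories consist of projective modules over von Neumann regular rings. We deduce that $K_{-2}$ of a von Neumann regular ring need not vanish, and that every partially ordered abelian group with an order unit embeds into $K_0$ of a unit-regular ring.

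As the main application, we answer the Separativity Problem of Ara, Goodearl, O'Meara and Pardo for exchange rings in the negative: over every field, there is a directly finite exchange algebra $\Lambda$ with $\Lambda^2\cong\Lambda^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Exact categories \cite{Quillen} serve two purposes: they support the diagram lemmas of homological algebra, and they have a $K$-theory. Their one-sided versions \cite{BC,Rump} keep only the axioms on deflations, or only those on inflations. Henrard and van Roosmalen \cite{HR} showed that the validity of the nine lemma in such a category is governed by the obscure axiom, and that this axiom is a cancellation property. Indeed, a sequence $X\to Y\to Z$ is a conflation in the obscure closure if and only if $X\oplus A\to Y\oplus A\to Z$ is a conflation for some object $A$. Passing to the closure does not change the derived category, so it costs nothing in $K$-theory.

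This raises the question of how far a category can be improved before its $K$-theory is lost. The extreme case is that of a \emph{split abelian} category, that is, an abelian category in which every short exact sequence splits. There, all homological questions disappear, and what remains is the behaviour of direct sums. The endomorphism rings in such a category are von Neumann regular (\emph{regular}, for short), and the cancellation of direct summands over these rings is an old subject \cite{Goodearl}.

In this paper, we show that this extreme case can be reached without losing $K$-theory, or even the order on $K_0$. We then use this to show that cancellation fails in ways that were not known to occur. Throughout, $k$ is a field, and all categories and functors are $k$-linear.

\subsection{Splitting the conflations}

Let $\cE$ be a deflation-exact category in which every morphism has a kernel. Examples are abelian categories, quasi-abelian categories, and the additive regular categories of \cite{HKRW}. We write $K_n(\cE)$, for $n\in\bZ$, for the $K$-groups of the bounded derived category with its standard enhancement. An element of $K_0(\cE)$ is \emph{positive} if it equals $[Z]-[Y]+[\ker g]$ for some morphism $g\colon Y\to Z$. In an abelian category, the positive elements are the classes of objects.

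\begin{theorem}\label{thm:Splitting}
Let $\cE$ be a deflation-exact category with kernels. There is a split abelian category $\cS$ and a faithful, kernel-preserving functor $F\colon\cE\to\cS$ with the following properties.
\begin{enumerate}
\item A sequence in $\cE$ is mapped to a short exact sequence if and only if it is a conflation in the obscure closure of $\cE$. Thus, $F$ is exact, and it reflects conflations if and only if $\cE$ satisfies the obscure axiom.
\item The map $K_n(\cE)\to K_n(\cS)$ is injective for all $n\in\bZ$.
\item An element of $K_0(\cE)$ is positive if and only if its image in $K_0(\cS)$ is positive.
\end{enumerate}
\end{theorem}

The first property alone can be obtained from the classical embedding theorems, with $\cS$ a category of vector spaces. The second one is reminiscent of Jouanolou's trick in algebraic geometry. The third one is the main point of the paper.

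Negative $K$-groups vanish for noetherian abelian categories \cite{Schlichting} and for stably coherent rings over which finitely presented modules have finite projective dimension \cite{AGH}. Neeman \cite{Neeman} found an abelian category with $K_{-2}\neq0$. Theorem \ref{thm:Splitting} moves his example to weak global dimension zero.

\begin{corollary}\label{cor:Negative}
There is a von Neumann regular ring $R$ with $K_{-2}(R)\neq0$.
\end{corollary}

\subsection{The ordered Grothendieck group of a regular ring}

Bergman and Dicks \cite{Bergman,BD} showed that finitely generated projective modules over hereditary rings can behave almost arbitrarily. Much less is known for regular rings. Goodearl \cite{GoodearlTorsion} constructed unit-regular rings with torsion in $K_0$, but these groups are still \emph{strictly unperforated}: if a positive multiple of $g$ is strictly positive, then so is $g$. The next theorem shows that there is no restriction on the ordered subgroups of $K_0$.

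\begin{theorem}\label{thm:Groups}
Let $G$ be a partially ordered abelian group with an order unit $u\neq0$. There is a unit-regular $k$-algebra $R$ and an injective homomorphism $\varphi\colon G\to K_0(R)$ such that $\varphi(u)=[R]$, and such that $\varphi(g)\geq0$ if and only if $g\geq0$.
\end{theorem}

For instance, take $G=\bZ$ with positive cone $\{0,2,3,4,\dots\}$ and $u=2$. We find a unit-regular ring $R$ and a projective module $B$ with $B^2\cong R^3$, such that $R$ is not a direct summand of $B$. The module $B$ has rank $3/2$ for every rank function, so rank functions do not even detect strict comparability.

\subsection{The separativity problem}

A ring is \emph{separative} if its finitely generated projective modules satisfy
\[A\oplus A\cong A\oplus B\cong B\oplus B\quad\Longrightarrow\quad A\cong B.\]
Ara, Goodearl, O'Meara and Pardo \cite{AGOP} showed that several open problems on regular rings, and more generally on exchange rings, have a positive answer for separative rings. One of these asks whether direct finiteness passes to matrix rings. Their \emph{Separativity Problem} asks whether every exchange ring, or at least every regular ring, is separative; see \cite{Levels} for a recent account. Abstract refinement monoids need not be separative \cite{Wehrung}, but, to our knowledge, no example coming from an exchange ring was known.

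\begin{theorem}\label{thm:Exchange}
For every $n\geq1$, there is an exchange $k$-algebra $\Lambda$ such that $M_n(\Lambda)$ is directly finite and $\Lambda^{n+1}\cong\Lambda^{n+2}$ as right $\Lambda$-modules. In particular, $\Lambda$ is not separative, and $M_{n+1}(\Lambda)$ is not directly finite.
\end{theorem}

The ring $\Lambda$ is the endomorphism ring of a countably generated projective module over a unit-regular ring. We do not settle the Separativity Problem for regular rings themselves; see remark \ref{rem:Regular}.

The passage from perforation to a finite module with an infinite multiple follows an idea of R{\o}rdam \cite{Rordam} for $C^*$-algebras (see also \cite{OPR}). There, the perforation comes from Euler classes, as in the work of Villadsen \cite{Villadsen}. Our source of perforation is algebraic. In \S\ref{sec:Universal}, we adjoin splittings freely, and describe the result by a normal form in the spirit of Bergman's constructions \cite{Bergman} and Stallings' foldings \cite{Stallings}. This gives an Euler characteristic which is left inverse to the map on $K_0$, but which does not preserve the order. In \S\ref{sec:Positivity}, we correct it by a fixed point argument. The closed subspaces used there are modelled on Cohn's bound modules \cite{Cohn}.

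\section{Preliminaries}

All categories, apart from ind-completions, are essentially small. For an additive category $\cE$, we write $K_0^\oplus(\cE)$ for the Grothendieck group with respect to direct sums. Nonconnective $K$-theory is additive, takes Verdier sequences to fibre sequences, and commutes with filtered colimits \cite{BGT}.

\subsection{One-sided exact categories with kernels}

A \emph{deflation-exact category} is an additive category with a class of kernel-cokernel pairs (the \emph{conflations}), closed under isomorphisms, whose cokernels (the \emph{deflations}) satisfy the following: every morphism $X\to0$ is a deflation, deflations compose, and pullbacks of deflations exist and are deflations. The \emph{obscure axiom} states that a morphism $g$ with a kernel is a deflation as soon as some composition $gh$ is.

Assume that $\cE$ has kernels. It is then idempotent complete and has all pullbacks, so the three obscure closures of \cite[\S7]{HR} agree. Their underlying category is $\cE$, and their deflations are the morphisms $g$ for which some $gh$ is a deflation of $\cE$. By \cite[proposition 1.4]{HR}, a conflation $X\to Y\to Z$ of the closure becomes a conflation of $\cE$ after adding a sequence $A\xrightarrow{1}A\to0$.

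We write $\modd\cE$ for the category of finitely presented contravariant functors on $\cE$. The following lemma is classical \cite{Auslander}.

\begin{lemma}\label{lem:Auslander}
Let $\cE$ be an additive category with kernels. The category $\modd\cE$ is abelian, and each of its objects has a projective resolution
\[0\to\Hom(-,\ker g)\to\Hom(-,Y)\to\Hom(-,Z)\]
for some $g\colon Y\to Z$. Hence, $\Kb(\cE)\simeq\Db(\modd\cE)$ and $K_0^\oplus(\cE)\cong K_0(\modd\cE)$, and the positive elements are those of the form $[Z]-[Y]+[\ker g]$.
\end{lemma}

The next proposition is the usual construction of the left heart (compare \cite{HKRW}).

\begin{proposition}\label{prop:Heart}
Let $\cE$ be a deflation-exact category with kernels. There is a faithful, kernel-preserving functor $y\colon\cE\to\cA$ to an abelian category with property (1) of theorem \ref{thm:Splitting}. It induces an equivalence $\Db(\cE)\simeq\Db(\cA)$, and identifies the positive elements of $K_0(\cE)$ and $K_0(\cA)$.
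\end{proposition}

\begin{proof}
Let $\eff\cE\subseteq\modd\cE$ consist of the functors all of whose elements are killed by deflations. As deflations compose, this is a Serre subcategory. Put $\cA=\modd\cE/\eff\cE$, and let $y$ be induced by the Yoneda embedding. It preserves kernels, and it is faithful since deflations are epimorphisms.

The functor $\coker\Hom(-,g)$ lies in $\eff\cE$ if and only if a deflation factors through $g$. So $y(g)$ is an epimorphism if and only if $g$ is a deflation of the closure. In particular, $y$ reflects isomorphisms, and property (1) follows.

Every object of $\eff\cE$ is thus resolved by a conflation of the closure, which is a direct summand of a conflation of $\cE$. Hence, the thick subcategory of $\Kb(\cE)\simeq\Db(\modd\cE)$ generated by the acyclic complexes consists of the complexes with cohomology in $\eff\cE$. The quotient is $\Db(\cA)$, by \cite{Miyachi}. The last statement follows from lemma \ref{lem:Auslander}.
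\end{proof}

\subsection{Regular rings and exchange rings}

A ring $R$ is \emph{regular} if $a\in aRa$ for all $a\in R$. If $X$ is an object of a split abelian category, then $\End(X)$ is regular. Moreover, the category $\add X$ of summands of finite sums of copies of $X$ is equivalent to the category of finitely generated projective $\End(X)$-modules.

We use the following facts about a regular ring $R$ (see \cite[chapters 1, 2 and 4]{Goodearl}). The finitely generated submodules of a projective module are direct summands, and they are closed under finite intersections. The ring $R$ is \emph{unit-regular} if and only if $A\oplus C\cong B\oplus C$ implies $A\cong B$ for finitely generated projective modules.

A module $Q$ is \emph{directly finite} if $Q\cong Q\oplus X$ implies $X=0$; this holds if and only if one-sided inverses in $\End(Q)$ are two-sided. A ring $\Lambda$ is an \emph{exchange ring} if, for every $a\in\Lambda$, there is an idempotent $e\in a\Lambda$ with $1-e\in(1-a)\Lambda$ (see \cite{Nicholson}). The following is a special case of a theorem of Oshiro \cite{Oshiro}. We include the short proof.

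\begin{lemma}\label{lem:Exchange}
If $P$ is a countably generated projective module over a regular ring, then $\End(P)$ is an exchange ring.
\end{lemma}

\begin{proof}
Let $a\in\End(P)$, and put $A=aP$ and $B=(1-a)P$. Let $x_1,x_2,\dots$ generate $P$. We construct increasing chains of finitely generated submodules $A_m\subseteq A$ and $B_m\subseteq B$ with $A_m\cap B_m=0$ and $x_m\in A_m+B_m$, starting from $A_0=B_0=0$.

Let $A'$ and $B'$ be generated by $ax_{m+1}$ and $(1-a)x_{m+1}$. Obtain $A_{m+1}$ by adding to $A_m$ a complement of $A'\cap(A_m+B_m)$ in $A'$. Then obtain $B_{m+1}$ by adding to $B_m$ a complement of $B'\cap(A_{m+1}+B_m)$ in $B'$.

We find $P=(\bigcup A_m)\oplus(\bigcup B_m)$. Let $e$ be the projection onto the first summand. As $P$ is projective, $e$ factors through $a$, and $1-e$ factors through $1-a$.
\end{proof}

\section{Universal splittings}\label{sec:Universal}

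The results of the introduction are obtained by iterating the following theorem. If $N$ is a subgroup of $K_0(\cA)$, we call an element of $K_0(\cA)/N$ positive if it is the class of an object, and we write $\gamma\leq\delta$ if $\delta-\gamma$ is positive.

\begin{theorem}\label{thm:Step}
Let $\cA$ be an abelian category, and let $N\subseteq K_0(\cA)$ be a subgroup. Let $\Pi$ be a set of pairs $(P,Q)$ of nonzero objects with $[P]-[Q]\in N$. There is an abelian category $\cA'$ and a faithful exact functor $i\colon\cA\to\cA'$ with the following properties.
\begin{enumerate}
\item The functor $i$ maps every short exact sequence to a split one, and $iP\cong iQ$ for all $(P,Q)\in\Pi$.
\item For all $A,B\in\cA$, if $[iA]\leq[iB]$ in $K_0(\cA')$, then $[A]\leq[B]$ in $K_0(\cA)/N$.
\item If $\Pi$ is empty, then $K_n(\cA)\to K_n(\cA')$ is split injective for all $n\in\bZ$.
\end{enumerate}
\end{theorem}

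In this section, we construct $\cA'$ and prove (1). Parts (2) and (3) are proved in \S\ref{sec:Positivity} and \S\ref{sec:Higher}. We put $\Gamma=K_0(\cA)/N$. We regard $\cA$ as an exact abelian subcategory of the Grothendieck category $\Ind\cA$, in which its objects are finitely presented.

\subsection{Pairs and cores}

We fix a set $\Xi$ of \emph{sorts}. A sort $\xi$ consists of an object $T_\xi\in\cA$ and a set $\Sigma_\xi$ of subobjects of $T_\xi$. We take
\begin{itemize}
\item one sort $(T,\{S\})$ for each isomorphism class of inclusions $S\subseteq T$ in $\cA$, and
\item one sort $(P\oplus Q,\{P,Q\})$ for each $(P,Q)\in\Pi$.
\end{itemize}
Note that distinct members of $\Sigma_\xi$ are incomparable, and that the positive element $c_\xi=[T_\xi/S]\in\Gamma$ does not depend on $S\in\Sigma_\xi$.

\begin{definition}
A \emph{pair} $(M,D)$ consists of an object $M\in\Ind\cA$ and a graded vector space $D=\bigoplus_{\xi\in\Xi}D_\xi$, where $D_\xi$ is a subspace of $\Hom(T_\xi,M)$. A morphism $(M,D)\to(M',D')$ is a morphism $f\colon M\to M'$ with $f\circ D_\xi\subseteq D'_\xi$ for all $\xi$. The pair $(M,D)$ is called
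\begin{enumerate}
\item \emph{reduced} (respectively, \emph{complete}) if the restriction $D_\xi\to\Hom(S,M)$ is injective (respectively, bijective) for all $\xi\in\Xi$ and $S\in\Sigma_\xi$,
\item \emph{finite} if $M\in\cA$ and $\dim D<\infty$,
\item a \emph{core} if it is finite and reduced.
\end{enumerate}
The \emph{Euler characteristic} of a finite pair is
\[\chi(M,D)=[M]-\sum_\xi(\dim D_\xi)\,c_\xi\in\Gamma.\]
\end{definition}

Pairs form an additive category. For a pair $X$, we write $D(X)$ for its graded vector space. Subspaces of $D$ are always assumed to be graded. For $V\subseteq D$, we write $\langle V\rangle\subseteq M$ for the sum of the images of the homogeneous elements of $V$. For a subobject $K\subseteq M$, we write $(M,D)/K$ for the pair formed by $M/K$ and the image of $D$.

We will use two operations on pairs.

\emph{Folding.} Let $C=(U,D)$ be a finite pair which is not reduced, so that some nonzero $d\in D_\xi$ vanishes on some $S\in\Sigma_\xi$. We replace $C$ by $C/\im d$. Every morphism from $C$ to a reduced pair kills $d$, and hence factors uniquely through $C/\im d$. The dimension of $D_\xi$ drops, no other dimension grows, and $\im d$ is a quotient of $T_\xi/S$. Therefore,
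\[\chi(C/\im d)\geq\chi(C).\]
After finitely many foldings, we arrive at a core.

\emph{Elementary extension.} Let $(M,D)$ be reduced, let $S\in\Sigma_\xi$, and let $z\colon S\to M$ be a morphism which is not the restriction of an element of $D_\xi$. Let $M^+$ be the pushout of $S\subseteq T_\xi$ along $z$. Let $d\colon T_\xi\to M^+$ be the canonical morphism, and put $D^+=D\oplus kd$. We have $M\subseteq M^+$ and $M^+/M=T_\xi/S$.

The pair $(M^+,D^+)$ is reduced. For the restriction to $S$, this holds by the choice of $z$. For another $S'\in\Sigma_\xi$, it holds because $S'\not\subseteq S$, so that $d|_{S'}$ does not factor through $M$. A morphism $f$ from $(M,D)$ to a complete pair $X$ extends uniquely to $(M^+,D^+)$: we must send $d$ to the element of $D(X)_\xi$ which restricts to $fz$. Finally, an elementary extension of a core is a core with the same Euler characteristic.

\begin{proposition}\label{prop:Completion}
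Every finite pair $C$ has a universal morphism $C\to\widehat C$ to a complete pair. If $C$ is a core, then $C$ is a subpair of $\widehat C$, and $\widehat C$ is a directed union of subpairs obtained from $C$ by finitely many elementary extensions.
\end{proposition}

\begin{proof}
By folding, we may assume that $C$ is a core. Put $C_0=C$. Given $C_m=(M_m,D_m)$, well-order the triples $(\xi,S,z\colon S\to M_m)$. Perform the elementary extension along each $z$ which is not yet a restriction, taking unions at limit ordinals, and call the result $C_{m+1}$. All these pairs are reduced. As each $S$ is finitely presented, $\widehat C=\bigcup_mC_m$ is complete. Its universal property follows from that of an elementary extension.

The last statement follows by transfinite induction. Indeed, if $(M,D)$ is a directed union of subpairs $C_\alpha$, then $z$ factors through $C_\alpha$ for all large $\alpha$, and $(M^+,D^+)$ is the directed union of the corresponding pairs $C_\alpha^+$.
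\end{proof}

\subsection{The category of completed cores}

Let $\cP$ be the full subcategory of pairs isomorphic to $\widehat C$ for some finite pair $C$. A \emph{core of} $X\in\cP$ is a subpair $C\subseteq X$ which is a core and for which $\widehat C\to X$ is an isomorphism. By proposition \ref{prop:Completion}, the cores of $X$ form a directed set, and every morphism from a finite pair to $X$ factors through one of them. An elementary extension of a core of $X$ is again a core of $X$.

\begin{lemma}\label{lem:Cores}
If $C\subseteq C'$ are cores of $X$, then $C'$ is obtained from $C$ by finitely many elementary extensions.
\end{lemma}

\begin{proof}
Write $C=(U,D)$ and $C'=(U',D')$. We use induction on $\dim D'-\dim D$. Suppose first that there are $d\in D'_\xi\setminus D_\xi$ and $S\in\Sigma_\xi$ such that $z=d|_S$ factors through $U$. As $C'$ is reduced, $z$ is not the restriction of an element of $D_\xi$. The elementary extension of $C$ along $z$ is a core of $X$ contained in $C'$, and we conclude by induction.

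Otherwise, all restrictions $D'_\xi/D_\xi\to\Hom(S,U'/U)$ are injective. So $C'/U=(U'/U,D'/D)$ is a core, and it embeds into its completion. The morphism from $C'$ to this completion extends to $X$ and vanishes on $C$, so it is zero. Hence, $U'=U$ and $D'=D$.
\end{proof}

We may therefore define $\chi(X)=\chi(C)$, for any core $C$ of $X$. This is additive on direct sums. As folding does not decrease the Euler characteristic, we have
\begin{equation}\label{eq:Folding}
\chi(\widehat C)\geq\chi(C)\quad\text{for every finite pair }C.
\end{equation}

For a morphism $f\colon C\to X$ from a finite pair to an object of $\cP$, we write $\coker f$ for the cokernel of $\widehat C\to X$. It exists by the next proposition.

\begin{proposition}\label{prop:Cokernels}
The category $\cP$ has cokernels. Moreover, if $C=(U,D)$ is a finite pair and $f\colon C\to X$ is injective on $D$, then
\[\chi(\coker f)\geq\chi(X)-\chi(C).\]
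\end{proposition}

\begin{proof}
Let $f\colon C\to X$ be any morphism, and choose a core $C'=(U',D')$ of $X$ through which it factors. The completion of $C'/f(U)$ has the universal property of $\coker f$. If $f$ is injective on $D$, then the image of $D'_\xi$ in $\Hom(T_\xi,U'/f(U))$ has dimension at most $\dim D'_\xi-\dim D_\xi$. Also, $[f(U)]\leq[U]$. So $\chi(C'/f(U))\geq\chi(C')-\chi(C)$, and we conclude by \eqref{eq:Folding}.
\end{proof}

Similarly, for a finite-dimensional subspace $V\subseteq D(X)$, there is a universal morphism $X\to X/V$ in $\cP$ which kills $V$. For any core $C$ of $X$ with $V\subseteq D(C)$, the object $X/V$ is the completion of $C/\langle V\rangle$.

We now define
\[\cA'=(\modd\cP^{\mathrm{op}})^{\mathrm{op}}.\]
This is an abelian category by lemma \ref{lem:Auslander}, and it contains $\cP$ as a full subcategory. For $A\in\cA$, let $iA\in\cP$ be the completion of the core $(A,0)$. Note that $\chi(iA)=[A]$.

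\begin{proof}[Proof of theorem \ref{thm:Step}(1)]
For $X=(M,D)\in\cP$, we have $\Hom(iA,X)=\Hom(A,M)$. So $i\colon\cA\to\cP$ preserves cokernels. It is faithful because $(A,0)$ embeds into $iA$.

For a sort $(T,\{S\})$, the maps $\Hom(S,M)\cong D_\xi\subseteq\Hom(T,M)$ are natural in $X$. By the Yoneda lemma, they give a retraction of $iS\to iT$. So $i$ maps short exact sequences to split ones, and it is exact as a functor to $\cA'$. For a sort $(P\oplus Q,\{P,Q\})$, the natural bijections $\Hom(P,M)\cong D_\xi\cong\Hom(Q,M)$ give $iP\cong iQ$.
\end{proof}

\begin{example}\label{ex:Negative}
The Euler characteristic of an object of $\cP$ need not be positive. Let $\cA$ be the category of finite-dimensional vector spaces, let $N=0$, and keep only two sorts, both of the form $k\subseteq k^2$. A complete pair is then a module over the free algebra $k\langle x,y\rangle$. The one-dimensional modules are cores with Euler characteristic $1-2=-1$.
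\end{example}

\section{Positivity}\label{sec:Positivity}

The goal of this section is to prove theorem \ref{thm:Step}(2). The positive elements of $K_0(\cA')$ are the classes $[X]-[Y]+[\coker f]$, for $f\colon X\to Y$ in $\cP$. Proposition \ref{prop:Cokernels} shows that $\chi$ is positive on such a class if $f$ is injective on $D(X)$. We first show that only a finite-dimensional and functorial part of $D(X)$ matters here. We then remove the kernel of $f$ on that part.

\subsection{Closed subspaces}

\begin{definition}
Let $X\in\cP$, and let $V\subseteq D(X)$ be a finite-dimensional subspace. A \emph{face} of $V$ consists of a sort $\xi$, a subobject $S\in\Sigma_\xi$, a nonzero linear form $\lambda\colon V_\xi\to k$, and a morphism $\pi\colon\langle V\rangle\to T_\xi/S$, such that
\[\pi\circ v=\lambda(v)\,q\quad(v\in V_\xi),\qquad\pi\circ v=0\quad(v\in V_\eta,\ \eta\neq\xi).\]
Here, $q\colon T_\xi\to T_\xi/S$ is the projection. We extend $\lambda$ by zero to all of $V$. The subspace $V$ is \emph{closed} if it has no face.
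\end{definition}

This notion depends only on the subpair $(\langle V\rangle,V)$.

\begin{lemma}\label{lem:Closed}
Every $X\in\cP$ has a largest closed subspace $\cl(X)$. It is contained in $D(C)$ for every core $C$ of $X$. Every morphism $f\colon X\to Y$ in $\cP$ maps $\cl(X)$ into $\cl(Y)$.
\end{lemma}

\begin{proof}
A face of $V+V'$ restricts to a face of $V$ or of $V'$, so a sum of two closed subspaces is closed. A face $(\lambda,\pi)$ of $f\circ V$ gives a face $(\lambda f,\pi f)$ of $V$, so the image of a closed subspace is closed.

Consider an elementary extension $(U^+,D\oplus kd)$ of a core $(U,D)$ of $X$, and a subspace $V\subseteq D\oplus kd$ which is not contained in $D$. The coefficient of $d$, together with the morphism $U^+\to U^+/U=T_\xi/S$, is a face of $V$. By proposition \ref{prop:Completion} and descending induction, every closed subspace lies in $D(C)$, for every core $C$ of $X$. As $D(C)$ is finite-dimensional, there is a largest closed subspace.
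\end{proof}

Thus, $\cl$ is an additive functor from $\cP$ to finite-dimensional graded vector spaces, and $\cl(iA)=0$ for all $A\in\cA$.

\begin{proposition}\label{prop:Inequality}
Let $f\colon X\to Y$ be a morphism in $\cP$, and let $V\subseteq\cl(X)$ be the kernel of $\cl(f)$. Then
\[\chi(X/V)-\chi(Y)+\chi(\coker f)\geq0.\]
\end{proposition}

\begin{proof}
Let $C=(U,D)$ be a core of $X$. We use induction on $\dim D$.

Assume first that $D$ is closed, so that $D=\cl(X)$. The morphism $f$ induces a morphism $C/\langle V\rangle=(U/\langle V\rangle,D/V)\to Y$, which is injective on $D/V$. As $Y$ is reduced, so is $C/\langle V\rangle$. It is therefore a core of $X/V$, and the claim follows from proposition \ref{prop:Cokernels}.

Assume now that $D$ has a face $(\xi,S,\lambda,\pi)$. Consider the cores
\[C_0=(\ker\pi,\ker\lambda)\ \subseteq\ C_1=(\langle D\rangle,D)\ \subseteq\ C.\]
Choose $d\in D_\xi$ with $\lambda(d)=1$. As $\pi d=q$, we have $\langle D\rangle=\ker\pi+\im d$ and $d^{-1}(\ker\pi)=S$. So $\langle D\rangle$ is the pushout of $S\subseteq T_\xi$ along $d|_S$, and $C_1$ is an elementary extension of $C_0$. Put $X_1=\widehat{C_0}=\widehat{C_1}$, and let $f_1$ be the composition $X_1\to X\to Y$. Both $\cl(X_1)$ and $\cl(X)$ are the largest closed subspace of $D$. The induction hypothesis, applied to the core $C_0$ of $X_1$, gives
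\begin{equation}\label{eq:A}
\chi(X_1/V)-\chi(Y)+\chi(\coker f_1)\geq0.
\end{equation}

Put $W=U/\langle D\rangle$. The morphism $f$ induces a morphism $(W,0)\to\coker f_1$, whose cokernel is $\coker f$. By proposition \ref{prop:Cokernels},
\begin{equation}\label{eq:B}
\chi(\coker f)\geq\chi(\coker f_1)-[W].
\end{equation}

Finally, fold $C_1/\langle V\rangle$ to a core $C_1/K$, where $K\subseteq\langle D\rangle$. Foldings only involve the images of elements of $D$, so the same foldings turn $C/\langle V\rangle$ into $C/K$. The pairs $C_1/K$ and $C/K$ have the same graded vector space, and hence $C/K$ is a core as well. It follows that
\begin{equation}\label{eq:C}
\chi(X/V)=\chi(X_1/V)+[W].
\end{equation}
Combining \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C} proves the claim.
\end{proof}

\subsection{A fixed point argument}

\begin{proof}[Proof of theorem \ref{thm:Step}(2)]
Assume that $[iA]\leq[iB]$ in $K_0(\cA')$. By lemma \ref{lem:Auslander}, applied to $\cP^{\mathrm{op}}$, there is a morphism $f\colon X\to Y$ in $\cP$, with cokernel $g\colon Y\to Z$, such that
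\[[X]-[Y]+[Z]=[iB]-[iA]\quad\text{in }K_0^\oplus(\cP).\]
So $X\oplus Z\oplus iA$ and $Y\oplus iB$ become isomorphic after adding an object $W\in\cP$. Replacing $f$ by $f\oplus1_W$, we obtain an isomorphism
\[\kappa\colon X\oplus Z\oplus iA\longrightarrow Y\oplus iB.\]
It restricts to an isomorphism $\cl(X)\oplus\cl(Z)\to\cl(Y)$.

For a subspace $V\subseteq\cl(Y)$, let $f_V$ be the composition $X\to Y\to Y/V$, and put
\[V_X=\ker\cl(f_V)\subseteq\cl(X),\qquad V_Z=g\circ V\subseteq\cl(Z).\]
Both subspaces grow with $V$. Hence, $\sigma(V)=\kappa(V_X\oplus V_Z)$ defines an order-preserving map from the set of subspaces of $\cl(Y)$ to itself. As $\cl(Y)$ is finite-dimensional, the chain $0\subseteq\sigma(0)\subseteq\sigma^2(0)\subseteq\cdots$ stabilizes. We thus find a subspace $V$ with $\sigma(V)=V$.

For this $V$, the isomorphism $\kappa$ induces an isomorphism
\[X/V_X\oplus Z/V_Z\oplus iA\ \cong\ Y/V\oplus iB.\]
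Comparing universal properties, we also have $\coker f_V\cong Z/V_Z$. Therefore,
\[[B]-[A]=\chi(X/V_X)-\chi(Y/V)+\chi(\coker f_V)\]
in $\Gamma$. The right-hand side is positive by proposition \ref{prop:Inequality}, applied to $f_V$.
\end{proof}

\section{The higher and negative \texorpdfstring{$K$}{K}-groups}\label{sec:Higher}

In this section, we complete the proofs of theorems \ref{thm:Step} and \ref{thm:Splitting}. Derived categories are regarded as stable $\infty$-categories. Nothing in this section is needed for theorems \ref{thm:Groups} and \ref{thm:Exchange}.

We recall two results. First, $\Db(\cE)$ is the universal stable $\infty$-category receiving an exact functor from an exact category $\cE$, see \cite{Klemenc}. Second, a stable $\infty$-category with a bounded $t$-structure and a noetherian heart has the same $K$-groups as its heart, and the negative ones vanish \cite{Barwick,AGH}.

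\begin{proof}[Proof of theorem \ref{thm:Step}(3)]
As $\Pi$ is empty, each $\Sigma_\xi$ has a single element $S_\xi$. Let $\cV$ be the category of finite-dimensional $\Xi$-graded vector spaces. Let $\cC$ be the category whose objects consist of $U\in\cA$ and $D\in\cV$, together with linear maps $D_\xi\to\Hom(T_\xi,U)$. It is abelian, with componentwise kernels and cokernels, and it contains the category $\cC_0$ of cores as a full subcategory. The functorial exact sequence
\[0\to(U,0)\to(U,D)\to(0,D)\to0\]
and additivity give $K(\cC)\simeq K(\cA)\oplus K(\cV)$.

Let $e_\xi\in\cC$ be given by $U=T_\xi/S_\xi$ and a one-dimensional space in degree $\xi$, whose generator maps to the projection. We have $\End(e_\xi)=k$, and $\Hom(e_\xi,e_\eta)=0$ for $\xi\neq\eta$. So the extension closure $\cL$ of these objects is an exact abelian subcategory of finite length, whose simple objects are the $e_\xi$ (see \cite{Ringel}). Let $\cN\subseteq\Db(\cC)$ consist of the complexes with cohomology in $\cL$. It has a bounded $t$-structure with heart $\cL$.

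By d\'evissage and the result recalled above, the functor $\cV\to\cN$ given by the objects $e_\xi$ is an equivalence on $K$-theory. Its composition with the projection $\Db(\cC)\to\Db(\cV)$ is the natural embedding. Hence, $K(\cA)\oplus K(\cN)\to K(\cC)$ is an equivalence. By localization, the functor
\[j\colon\Db(\cA)\to\Db(\cC)/\cN,\qquad U\mapsto(U,0),\]
is an equivalence on $K$-theory. It remains to factor $j$ through $\Db(\cA')$.

For $X\in\cP$, the presheaf $\Hom(-,X)$ on $\cC_0$ is the filtered colimit of the cores of $X$. This defines a functor $\cP\to\Ind\cC_0$, which we compose with $\Ind\cC_0\to\Ind(\Db(\cC)/\cN)$. An elementary extension is a monomorphism in $\cC$ whose cokernel is some $e_\xi$, so it becomes invertible in $\Db(\cC)/\cN$. By lemma \ref{lem:Cores}, the composite functor takes values in $\Db(\cC)/\cN$, and it maps $X$ to any of its cores. It is thus additive, and it extends to an exact functor on $\Kb(\cP)\simeq\Db(\cA')$. The composition
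\[\Db(\cA)\to\Db(\cA')\to\Db(\cC)/\cN\]
agrees with $j$ on $\cA$, and hence on $\Db(\cA)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:Splitting}]
Let $y\colon\cE\to\cA_0$ be as in proposition \ref{prop:Heart}. Put $\cA_{m+1}=\cA_m'$, using theorem \ref{thm:Step} with $N=0$ and $\Pi=\emptyset$, and let $\cS$ be the colimit of the categories $\cA_m$. It is abelian, and the functors $\cA_m\to\cS$ are faithful and exact. So they also reflect exactness, which gives (1). Every short exact sequence in $\cS$ comes from some $\cA_m$ and splits in $\cA_{m+1}$, so $\cS$ is split abelian.

We have $K_n(\cS)=\varinjlim K_n(\cA_m)$, and a positive element of $K_0(\cS)$ is already positive at a finite stage. Thus, (2) and (3) follow from parts (3) and (2) of theorem \ref{thm:Step}.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:Negative}]
The abelian category with $K_{-2}\neq0$ in \cite{Neeman} is built from vector bundles on a singular projective curve, and is linear over the ground field. Theorem \ref{thm:Splitting} gives a split abelian category $\cS$ with $K_{-2}(\cS)\neq0$. As $\cS$ is the directed union of the split exact categories $\add X$, we have $K_{-2}(\End(X))\neq0$ for some $X\in\cS$.
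\end{proof}

\section{Cancellation over regular rings and exchange rings}

\subsection{Embedding ordered groups}

\begin{proof}[Proof of theorem \ref{thm:Groups}]
Let $\cA_0$ be the semisimple category with one simple object $L_g$, with endomorphism ring $k$, for each $g>0$ in $G$. Put $L_0=0$. Let $N$ be the kernel of the map $K_0(\cA_0)\to G$ given by $[L_g]\mapsto g$. As $G$ has an order unit, it is generated by its positive elements. So $K_0(\cA_0)/N\cong G$ as ordered groups.

We apply theorem \ref{thm:Step} repeatedly, with this $N$ in the first step and with $N=0$ afterwards. Each time, we let $\Pi$ contain, up to isomorphism, all pairs of nonzero objects with the same class modulo $N$. As in the proof of theorem \ref{thm:Splitting}, the colimit $\cS$ is split abelian. Moreover:
\begin{enumerate}
\item[(a)] $L_g\oplus L_h\cong L_{g+h}$ in $\cS$, for all $g,h\geq0$;
\item[(b)] if $[L_g]\leq[L_h]$ in $K_0(\cS)$, then $g\leq h$;
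\item[(c)] nonzero objects of $\cS$ with the same class in $K_0(\cS)$ are isomorphic.
\end{enumerate}

Let $\cJ\subseteq\cS$ consist of the objects $J$ with $[J]\leq0$. It is closed under sums and summands, so it is a Serre subcategory, and $\cS/\cJ$ is split abelian. As all sequences in $\cS$ split, every morphism of $\cS/\cJ$ comes from $\cS$. Hence, $A\cong B$ in $\cS/\cJ$ if and only if $A\oplus J\cong B\oplus J'$ in $\cS$ for some $J,J'\in\cJ$.

We claim that $\cS/\cJ$ satisfies cancellation. If $A\oplus C\cong B\oplus C$ in $\cS/\cJ$, then $[A\oplus J]=[B\oplus J']$ in $K_0(\cS)$ for some $J,J'\in\cJ$. If both of these objects are nonzero, they are isomorphic by (c). Otherwise, both have class zero and lie in $\cJ$. In either case, $A\cong B$ in $\cS/\cJ$.

It follows that the endomorphism ring $R$ of $L_u$ in $\cS/\cJ$ is unit-regular. By (a), every $L_g$ lies in $\add L_u$, and $g\mapsto[L_g]$ extends to an order-preserving homomorphism $\varphi\colon G\to K_0(R)$ with $\varphi(u)=[R]$.

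Let $g,h\geq0$ be such that $\varphi(g)\leq\varphi(h)$. By cancellation, $L_g$ is a summand of $L_h$ in $\cS/\cJ$. So $L_g\oplus C\oplus J\cong L_h\oplus J'$ in $\cS$, with $J,J'\in\cJ$. The element $[L_h]-[L_g]=[C]+[J]-[J']$ of $K_0(\cS)$ is positive, and (b) gives $g\leq h$. Thus, $\varphi$ reflects the order. As $G$ is partially ordered, $\varphi$ is injective.
\end{proof}

\subsection{Non-separative exchange rings}

We apply theorem \ref{thm:Groups} to a group in which the order unit can be divided by $n+1$ in infinitely many independent ways.

\begin{proposition}\label{prop:Projective}
For every $n\geq1$, there is a nonzero unit-regular $k$-algebra $R$ and a countably generated projective $R$-module $P$ such that $P^{n+1}$ is free of infinite rank and $P^n$ is directly finite.
\end{proposition}

\begin{proof}
Let $G\subseteq\bZ\oplus(\bZ/(n+1))^{(\bN)}$ be the subgroup generated by the elements $\ell_j=(1,e_j)$, where $e_1,e_2,\dots$ is the standard basis. Take the monoid generated by the $\ell_j$ as the positive cone. This is a partial order, as the first coordinate shows. The element $u=(n+1,0)$ equals $(n+1)\ell_j$ for each $j$, so it is an order unit. For all $m$, we have
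\begin{equation}\label{eq:Perforation}
u\not\leq n(\ell_1+\dots+\ell_m).
\end{equation}
Indeed, suppose that $n(\ell_1+\dots+\ell_m)-u=\sum_ja_j\ell_j$ with all $a_j\geq0$. The second coordinate gives $a_j\equiv n$ modulo $n+1$ for $j\leq m$, so that $\sum a_j\geq nm$. The first coordinate gives $\sum a_j=nm-n-1$, a contradiction.

By theorem \ref{thm:Groups}, there is a unit-regular algebra $R$ and finitely generated projective right modules $L_j$ with $L_j^{n+1}\cong R$, such that $R$ is not a summand of any $(L_1\oplus\dots\oplus L_m)^n$. Put
\[P=\bigoplus_{j\geq1}L_j,\qquad Q=P^n.\]
Then $P^{n+1}\cong R^{(\bN)}$. There is no epimorphism $Q\to R$, as a section would take values in a finite partial sum.

Consider the ideals $I\subseteq R$ such that $1-\psi(x)\notin I$ for all $\psi\in\Hom(Q,R)$ and all $x\in Q$. They are proper, the zero ideal is one of them, and they are closed under unions of chains. Choose a maximal one, and replace $R$, $P$ and $Q$ by their reductions modulo this ideal. The new ring is nonzero and unit-regular, and we still have $P^{n+1}\cong R^{(\bN)}$. As homomorphisms out of a projective module lift, there is still no epimorphism $Q\to R$. By maximality, every nonzero ideal of $R$ now contains an element of the form $1-\psi(x)$.

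Suppose that $Q\cong Q\oplus X$ with $X\neq0$. A nonzero cyclic submodule of $X$ is a summand, and it is isomorphic to $eR$ for a nonzero idempotent $e$. Applying the previous paragraph to the ideal $ReR$, we find
\[1=\psi(x)+\sum_{t=1}^ra_teb_t\qquad(a_t,b_t\in R).\]
This gives an epimorphism $Q\oplus(eR)^r\to R$. But $Q\oplus(eR)^r$ is a summand of $Q\oplus X^r\cong Q$, so we obtain an epimorphism $Q\to R$. This contradiction shows that $Q$ is directly finite.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:Exchange}]
Let $R$ and $P$ be as in proposition \ref{prop:Projective}, and put $\Lambda=\End_R(P)$. It is an exchange ring by lemma \ref{lem:Exchange}, and $M_n(\Lambda)=\End_R(P^n)$ is directly finite. We have
\[P^{n+1}\cong R^{(\bN)}\cong(R^{(\bN)})^{(\bN)}\cong P^{(\bN)},\]
and hence $P^{n+1}\cong P^{n+2}$. Applying $\Hom_R(P,-)$ gives $\Lambda^{n+1}\cong\Lambda^{n+2}$, so $M_{n+1}(\Lambda)$ is not directly finite.

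Put $A=\Lambda^n$ and $B=\Lambda^{n+1}$. As $2n\geq n+1$, the modules $A\oplus A$, $A\oplus B$ and $B\oplus B$ are all isomorphic to $B$. However, $A$ is directly finite and $B$ is not. Thus, $\Lambda$ is not separative.
\end{proof}

\begin{remark}\label{rem:Regular}
Proposition \ref{prop:Projective} shows that separativity fails for countably generated projective modules over a unit-regular ring. For finitely generated modules over regular rings, the question remains open. A failure of separativity is invisible in the Grothendieck group, and the proof of theorem \ref{thm:Step}(2) cancels in that group when it uses the isomorphism $\kappa$. We do not know whether the functor $i$ also reflects the order on the Grothendieck monoid.
\end{remark}

\end{document}
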